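# Propagation principle and geometric control for Lipschitz metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Defect measures of waves travel along geodesics when the metric is of class $C^1$, and the geometric control theorem of Bardos, Lebeau and Rauch rests on this fact. For a Lipschitz metric the gradient may oscillate on the scale of the wavelength and scatter energy between distant directions.

We show that the outcome depends on the dimension. On a surface, a compensation effect excludes all scattering except reversal of direction. This gives a propagation principle for one-scale H-measures along generalised geodesics, and the geometric control theorem, with no loss in the control time, for every Lipschitz metric. In contrast, every closed manifold of dimension at least three carries a Lipschitz metric and an open set which satisfy the geometric control condition, while observability fails for all times.

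**Keywords:** one-scale H-measure, semiclassical measure, propagation principle, compactness by compensation, observability

**Mathematics subject classification:** 35L05, 35A27, 35B27, 93B07

## 1. Introduction

### Overview

A weakly convergent sequence of waves may keep part of its energy in oscillations and concentrations. H-measures [17, 25] and semiclassical measures [18] record where in phase space this energy lies, and Tartar's one-scale H-measures [26] combine the two. The *localisation principle* confines such a measure to the characteristic set, and the *propagation principle* transports it along rays. Antonić, Erceg and Lazar [3] proved the former for one-scale H-measures with merely continuous coefficients, and proposed the latter as the next step. Propagation is more demanding, because rays are defined by derivatives of the coefficients. The classical transport equations [2, 25] assume that these derivatives are continuous.

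The best known application of propagation is the theorem of Rauch and Taylor [23] and of Bardos, Lebeau and Rauch [4]: waves are observable from an open set $\omega$ in time $T$ if every ray of length $T$ meets $\omega$. Burq [6] extended it to $C^2$ coefficients. Burq, Dehman and Le Rousseau [7, 8] reached $C^1$, where rays exist but are not unique, and also treated small Lipschitz perturbations of $C^1$ metrics. For Hölder coefficients observability can fail, by a construction of Castro and Zuazua [10].

The Lipschitz class lies between these results. In one dimension it suffices for observability (see [13] for finer results). In higher dimensions, to our knowledge, it has been reached only perturbatively or under multiplier-type conditions (cf. [12]). Propagation results below $C^1$ concern particular singularities [14, 16] or averaged data [1]. The roughness of the observation region is a separate problem [9].

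We decide whether the geometric control theorem holds for Lipschitz metrics on closed manifolds, with rays understood in the sense of Filippov [15].

* **In dimension two it holds.** One-scale H-measures of waves propagate along generalised geodesics, up to reversals of direction (Theorem 3). The geometric control condition in time $T$ implies observability in time $T$ (Theorem 4).
* **In every dimension $d\ge3$ it fails**, even for a metric that is differentiable at each point and smooth outside a two-dimensional torus (Theorem 5). It remains true if the gradient of the metric has vanishing mean oscillation.

The mechanism is Bragg scattering. A ripple of height $h$ and period comparable to $h$ has bounded gradient, and it exchanges energy at a rate of order one between two waves of wavelength $h$. A fixed Lipschitz function can contain such ripples only on sets whose measure tends to zero with $h$. In the plane, two transversal waves cannot both concentrate on such a set. In three dimensions they can, inside a thin layer.

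Several ingredients are classical. The planar estimate is an interaction inequality of the kind used by Glimm [19] and Bony [5]. Following a ray in space rather than in time is the idea behind one-dimensional sidewise energy estimates. The reduction to a single frequency band goes back to Lebeau [22]. The counterexample uses the two-beam equations of X-ray diffraction [24], and gives each frequency its own region, as in [10].

The next section introduces waves, rays and measures. The third contains a localisation principle for the scattering, from which the propagation principle is derived in the fourth. The last section is devoted to observability and to the counterexample.

### Notation

We write $z=(t,x)$, $\zeta=(\tau,\xi)$ and $D=-i\partial$, and sum over repeated indices. The Fourier multiplier with symbol $\phi(h\zeta)$ is denoted by $\phi(hD)$, so our frequencies differ from those of [3] by a factor $2\pi$. The map $\iota$ changes the sign of the spatial frequency and fixes all other variables. To a measure $\mu$ on phase space we associate
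$$\sigma=\mu+\iota_*\mu .$$
Constants $C$ never depend on the small parameter $h$. We pass to subsequences without changing notation.

## 2. Overview of waves, rays and measures

### Waves

Let $M$ be a smooth, closed, connected manifold of dimension $d\ge2$, with a Lipschitz Riemannian metric $g$ and a positive Lipschitz density $\kappa\,dx$. The operator $\Delta=\kappa^{-1}\partial_i\,\kappa g^{ij}\partial_j$ is self-adjoint on $L^2(M,\kappa\,dx)$, with domain $H^2(M)$. In a chart the wave equation reads
$$\partial_t^2u-\partial_i(g^{ij}\partial_ju)=b^j\partial_ju,\qquad b^j=g^{ij}\partial_i\log\kappa\in L^\infty .\tag{2.1}$$
The positive results are proved under the following hypothesis.

**(H)** Either $d=2$, or the first derivatives of $g^{ij}$ and $\kappa$ belong locally to VMO.

Let $\mathcal W$ be the Hilbert space of solutions
$$u=\sum_{\lambda\in\mathbf R}e^{i\lambda t}u_\lambda,\qquad -\Delta u_\lambda=\lambda^2u_\lambda,\qquad \|u\|^2=\sum_\lambda\|u_\lambda\|_{L^2}^2<\infty .$$
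The subspace $\mathcal W^+$ is defined by $\lambda>0$, and $\mathcal W_h$ by $1/2\le h\lambda\le2$. On $\mathcal W^+$ we have $\|u(t)\|_{L^2}=\|u\|$ for all $t$. If $U$ is a solution with finite energy $E(U)=\|\partial_tU(0)\|_{L^2}^2+\|\nabla_gU(0)\|_{L^2}^2$, then $\partial_tU\in\mathcal W$, and its squared norm is comparable to $E(U)$.

### Generalised geodesics

In a chart, let $\mathcal F(x)$ be the intersection, over $r>0$, of the closed convex hulls of the essential range of $(\partial_kg^{ij})$ on the ball $B(x,r)$. These sets are non-empty, compact and convex, and $\mathcal F$ has closed graph.

A *generalised bicharacteristic* is a Lipschitz curve $(x(s),\nu(s))$ with $|\nu|_g=1$ which, for almost every $s$, satisfies
$$\dot x^i=g^{ij}(x)\nu_j,\qquad \dot\nu_k=-\tfrac12G_k^{ij}\nu_i\nu_j\quad\text{for some }G\in\mathcal F(x).\tag{2.2}$$
Its projection to $M$ is a *generalised geodesic*. The notion is independent of the chart, as a smooth change of variables acts on $(g^{ij},\partial_kg^{ij})$ linearly, with continuous coefficients. For $g\in C^1$ we recover the curves used in [7].

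We shall use the closure theorem for differential inclusions [11, 15]. If a bounded set-valued field has convex values and closed graph, then uniform limits of its solutions are solutions. The same holds for approximate solutions whose distance from the graph tends to zero.

An open set $\omega\subseteq M$ satisfies the *geometric control condition in time $T$* if every generalised geodesic $x:[0,T]\to M$ meets $\omega$. By the closure theorem and the Arzelà–Ascoli theorem, it then also satisfies the condition in some time $T'<T$.

### Measures of waves

Let $u_n\rightharpoonup0$ in $\mathcal W^+$. By the localisation principle, its H-measure is carried by the cone $\tau=|\xi|_g$. We regard it as a measure in the variables $(z,\nu)$, where $\nu=\xi/\tau$ belongs to the unit cosphere bundle $S^*M$. Its projection to the variable $z$ is the weak limit of $|u_n|^2$. A change of chart multiplies it by a positive continuous density, so its support is intrinsic [17, 25].

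The one-scale H-measure $\mu$ with characteristic length $(h_n)$ also records the rescaled frequency [3, Theorems 6 and 11]. It is thus a measure on $\mathbf R\times S^*M\times[0,\infty]$, with variables $(z,\nu,\tau)$. The values $\tau=0$ and $\tau=\infty$ correspond to the two spheres added in the compactification. Let $\varrho$ be a smooth real function, constant near $0$ and near $\infty$. By the commutation lemma [3, Lemma 2],
$$\text{the projection of }\varrho(\tau)^2\mu\text{ to the variables }(z,\nu)\text{ is the H-measure of }\varrho(h_nD_t)u_n .\tag{2.3}$$

## 3. Localisation principle for the scattering

### One characteristic length

Consider $u_h\in\mathcal W_h$ with $\|u_h\|=1$, where $h\to0$ along a sequence. Fix an open set $O$, relatively compact in the product of $\mathbf R$ with a chart. Let $\chi_*$ be a cutoff function equal to $1$ near $\overline O$, and put $u=\chi_*u_h$. Extend $g^{ij}$ to a Lipschitz elliptic matrix on $\mathbf R^d$, constant outside a compact set. Define
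$$\mathcal P=hD_i\,g^{ij}\,hD_j-(hD_t)^2,\qquad p=g^{ij}\xi_i\xi_j-\tau^2 .$$
Equation (2.1) and elliptic regularity give
$$\|(hD)^\alpha u\|_{L^2}\le C\quad(|\alpha|\le2),\qquad\|\mathcal Pu\|_{L^2}\le Ch,\qquad\mathcal Pu=ih\,b^jhD_ju\ \text{ in }O.\tag{3.1}$$

The semiclassical measure $\mu$ of $u$ is determined by
$$\lim_h\int\chi\,|\phi(hD)u|^2dz=\int\chi(z)|\phi(\zeta)|^2d\mu .$$
By localisation it is supported in $\{\tau=|\xi|_g\in[1/2,2]\}$. Hence, if $\theta\in C_c^\infty$ equals $1$ on a large ball, (3.1) implies
$$(1-\theta(hD))(hD)^\alpha u\to0\quad\text{in }L^2,\qquad|\alpha|\le1 .\tag{3.2}$$

Let $\phi\in C_c^\infty$. Estimating the kernel gives $\|[g^{ij},\phi(hD)]\|_{L^2\to L^2}\le Ch$. The same bound holds for
$$hD_i[g^{ij},\phi(hD)]=[hD_i,g^{ij}]\phi(hD)+[g^{ij},hD_i\phi(hD)].$$
Therefore $w=\phi(hD)u$ satisfies
$$\mathcal Pw=\phi(hD)\mathcal Pu+hD_i[g^{ij},\phi(hD)]hD_ju=O(h)\quad\text{in }L^2 .\tag{3.3}$$
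Finally, the current of $w$ obeys the identity
$$J=2\,\mathrm{Re}\,\big(-\bar w\,hD_tw,\ \bar w\,g^{ij}hD_jw\big),\qquad\mathrm{div}_zJ=2\,\mathrm{Re}\Big(\frac ih\,\bar w\,\mathcal Pw\Big).\tag{3.4}$$

### Preliminary lemmata

**Lemma 1.** *Let $X,Y\in W^{1,1}(\mathbf R^2;\mathbf R^2)$ be smooth and bounded, with $X_1,Y_1\ge0$. Then*
$$\Big|\int(X_1Y_2-X_2Y_1)\,dx\Big|\le2\,\|\mathrm{div}X\|_{L^1}\|\mathrm{div}Y\|_{L^1}.$$

Dem. Integration of the divergence over a half-plane gives $\int X_1\,dx_2\le\|\mathrm{div}X\|_{L^1}$ for almost every $x_1$, and likewise for $Y$. Put
$$\Theta=\int_{-\infty}^{x_2}X_1\,dx_2',\qquad R=\int_{-\infty}^{x_2}\mathrm{div}X\,dx_2' .$$
Then $0\le\Theta\le\|\mathrm{div}X\|_{L^1}$ and $\nabla\Theta=(R-X_2,X_1)$. Integrating $Y\cdot\nabla\Theta$ by parts we find
$$\int(X_1Y_2-X_2Y_1)\,dx=-\int\Theta\,\mathrm{div}Y\,dx-\int Y_1R\,dx .$$
As $|R|\le\int|\mathrm{div}X|\,dx_2$, each term on the right is bounded by $\|\mathrm{div}X\|_{L^1}\|\mathrm{div}Y\|_{L^1}$. **Q.E.D.**

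**Lemma 2.** *Let $d=2$, let $z_0=(t_0,x_0)\in O$, and let $\xi_0,\xi_0'$ be linearly independent. There is a $\delta>0$ with the following property. Take $\tilde\chi\in C_c^\infty(B(z_0,\delta))$, and $\phi,\phi'\in C_c^\infty$ supported in $\{|\xi-\xi_0|<\delta\}$ and $\{|\xi-\xi_0'|<\delta\}$ respectively. Put*
$$w=\phi(hD)(\tilde\chi u),\quad w'=\phi'(hD)(\tilde\chi u),\quad F=\int|w|^2dt,\quad F'=\int|w'|^2dt .$$
*Then $\int_{\mathbf R^2}FF'\,dx\le C$.*

Dem. Compose $g^{ij}$ with the nearest point projection onto $\overline B(x_0,\delta)$. This leaves $\mathcal P(\tilde\chi u)=O(h)$ unchanged, and now $|g^{ij}-g^{ij}(x_0)|\le C\delta$ on the whole plane. Let $\bar J(x)$ be the time integral of the spatial part of the current of $w$. By (3.3) and (3.4), applied to $\tilde\chi u$, we have $\|\mathrm{div}\bar J\|_{L^1}\le C$.

Let $K$ be the kernel $(1+|x|^2)^{-2}$, dilated to the scale $h/\delta$ and normalised in $L^1$. Note that $K*K\le CK$. The spatial spectrum of $w$ lies in $h^{-1}B(\xi_0,\delta)$. Hence $w$ and $(hD_x-\xi_0)w$ are convolutions of $w$ with kernels bounded by $CK$ and $C\delta K$ respectively. It follows that
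$$F\le C\,K*F,\qquad\int|(hD_x-\xi_0)w|^2dt\le C\delta^2\,K*F,$$
with constants independent of $\delta$. With $v^i=2g^{ij}(x_0)\xi_{0,j}$, the field $X=K*\bar J$ therefore satisfies
$$|X-v\,(K*F)|\le C\delta\,K*F,\qquad\|\mathrm{div}X\|_{L^1}\le C_\delta .$$
In the same way $w'$ produces a field $Y$ and a vector $v'$.

The vectors $v,v'$ are independent, so after a linear change of variables $v=(1,-1)$ and $v'=(1,1)$. For small $\delta$ we then have $X_1,Y_1\ge0$ and
$$X_1Y_2-X_2Y_1\ge(K*F)(K*F')\ge C^{-1}FF' .$$
Lemma 1 completes the proof. **Q.E.D.**

### The scattering distribution

For $V\in L^\infty(\mathbf R^d)$ and $m\in C_c^\infty(O\times\mathbf R^{1+d}\times\mathbf R^{1+d})$, define
$$Q_h^V(m)=(2\pi)^{-2-2d}\iiint V(x)\,e^{iz\cdot(\zeta'-\zeta)}\,m(z,h\zeta,h\zeta')\,\overline{\hat u(\zeta)}\,\hat u(\zeta')\,d\zeta\,d\zeta'dz .$$
Fourier inversion of $m$ gives $|Q_h^V(m)|\le C\|V\|_{L^\infty}\|\hat m\|_{L^1}$. Along a subsequence, $Q_h^V$ thus converges to a distribution $Q^V$. For $m=\chi(z)\overline{\phi(\zeta)}\phi'(\zeta')$ we have
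$$Q_h^V(m)=\int V\chi\;\overline{\phi(hD)u}\;\phi'(hD)u\,dz,$$
and consequently
$$|Q^V(m)|^2\le\|V\|_{L^\infty}^2\int|\chi||\phi|^2d\mu\int|\chi||\phi'|^2d\mu .\tag{3.5}$$
The distribution $Q^V$ describes the coupling of the frequencies $\zeta$ and $\zeta'$ by the coefficient $V$.

**Theorem 1. (localisation of the scattering)** *Assume (H), and let $V$ be one of the functions $\partial_kg^{ij}$ or $b^j$. There are functions $V^\pm$ on phase space, with $|V^\pm|\le C_d\|V\|_{L^\infty}$, such that*
$$Q^V(m)=\int m(z,\zeta,\zeta)\,V^+d\mu+\int m(z,\zeta,\iota\zeta)\,V^-d\sigma .\tag{3.6}$$
*Moreover, $G_k^{ij}:=(\partial_kg^{ij})^+$ satisfies $G\in\mathcal F(x)$ almost everywhere with respect to $\mu$.*

Dem. **I.** We first determine the support. Let $(z_0,\zeta_0,\zeta_0')\in\mathrm{supp}\,Q^V$. By (3.5), both $(z_0,\zeta_0)$ and $(z_0,\zeta_0')$ belong to $\mathrm{supp}\,\mu$. As $V\chi$ is smooth in $t$, integration by parts in time shows that $\tau_0=\tau_0'$. Hence $|\xi_0|_g=|\xi_0'|_g\ne0$.

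Suppose that $\xi_0'\ne\pm\xi_0$, so that these vectors are independent. It suffices to show that $Q^V$ annihilates the products $m=\chi_0(t)\chi_1(x)\overline{\phi(\zeta)}\phi'(\zeta')$ supported close to our point. Choose $\tilde\chi$ equal to $1$ near $\mathrm{supp}\,\chi_0\chi_1$, and define $w,w'$ as in Lemma 2. Then
$$Q_h^V(m)=\int\chi_0\chi_1V\,\bar ww'\,dz+o(1).$$
The spatial spectrum of $\bar ww'$ lies in a small ball about $(\xi_0'-\xi_0)/h$. We may therefore replace $\chi_1V$ by
$$V_h=\psi(hD_x)(\chi_1V),$$
for a suitable fixed $\psi\in C_c^\infty(\mathbf R^d\setminus\{0\})$.

In the VMO case $\|V_h\|_{L^\infty}\to0$, since the kernel of $\psi(hD_x)$ has mean zero. If $d=2$, then $\|V_h\|_{L^2}\to0$ by the Plancherel formula, and Lemma 2 gives
$$\Big|\int\chi_0V_h\,\bar ww'\,dz\Big|\le C\int|V_h|\sqrt{FF'}\,dx\le C\|V_h\|_{L^2}\to0 .$$
In both cases $Q^V(m)=0$. Thus $\zeta'=\zeta$ or $\zeta'=\iota\zeta$ on the support of $Q^V$, and these two parts of the support are disjoint.

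**II.** Next we show that $Q^V$ is a measure. Take a partition of unity $(\theta_\alpha)$ in the variables $(z,\zeta,\zeta')$, consisting of translates of a product of bump functions at scale $\delta$. Expand $m$ in a Fourier series on a cube of side $C\delta$ about the centre $c_\alpha$ of $\mathrm{supp}\,\theta_\alpha$, after cutting off $m-m(c_\alpha)$. This represents $m\theta_\alpha$ as a series of unimodular product exponentials multiplied by $\theta_\alpha$. The sum of the moduli of the coefficients is at most $|m(c_\alpha)|+C_m\delta$.

Apply (3.5) to each term. By part I, each cube in $(z,\zeta)$ is paired with a bounded number of cubes in $\zeta'$, lying near $\zeta$ or near $\iota\zeta$. Summing and letting $\delta\to0$ we obtain
$$|Q^V(m)|\le C_d\|V\|_{L^\infty}\Big(\int|m(z,\zeta,\zeta)|\,d\mu+\int|m(z,\zeta,\iota\zeta)|\,d\sigma\Big).$$
This proves (3.6).

**III.** Let $\chi\ge0$, and let $\phi$ be real with $\phi\,(\phi\circ\iota)=0$. Then (3.6) gives
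$$\int\chi\phi^2V^+d\mu=\lim_h\int V\chi\,|\phi(hD)u|^2dz .$$
Hence $G$ is real. Furthermore, for every linear functional $L$ and every ball $B$,
$$L(G)\le\mathop{\rm ess\,sup}_BL(\partial g^{-1})\qquad\mu\text{-a.e. over }B .$$
Using countably many functionals and balls, we conclude that $G\in\mathcal F(x)$ almost everywhere. **Q.E.D.**

## 4. Propagation principle

### The transport equation

**Theorem 2.** *Assume (H), and let $\mu$ and $G$ be as in Theorem 1. There is a function $c$, bounded by a constant depending only on $g$, $\kappa$ and $O$, such that*
$$\int\Big(\partial_\zeta p\cdot\partial_za-G_k^{ij}\xi_i\xi_j\,\partial_{\xi_k}a\Big)\,d\mu=\int a\,c\,d\sigma,\qquad a\in C_c^1(O\times\mathbf R^{1+d}).\tag{4.1}$$

Dem. By polarisation, a partition of unity and density, it is enough to consider $a=\chi(z)\phi(\zeta)^2$, with $\chi,\phi$ real and smooth and $\phi\,(\phi\circ\iota)=0$. Here we use that $\xi\ne0$ on $\mathrm{supp}\,\mu$. Put $w=\phi(hD)u$. From (3.4),
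$$\int\nabla\chi\cdot J\,dz+2\,\mathrm{Re}\,\frac ih\int\chi\,\bar w\,\mathcal Pw\,dz=0 .\tag{4.2}$$
The first integral tends to $\int\partial_\zeta p\cdot\partial_za\,d\mu$. In the second we insert the two terms of (3.3), taking the function $\theta$ in (3.2) equal to $1$ near $\mathrm{supp}\,\phi$.

By (3.1) and (3.2), the first of these terms gives
$$\frac ih\int\chi\bar w\,\phi(hD)\mathcal Pu\,dz=-\int b^j\chi\,\overline{\phi^2(hD)u}\;hD_ju\,dz+o(1)\longrightarrow-Q^{b^j}\big(a(z,\zeta)\,\xi_j'\theta(\zeta')\big).$$
By (3.6), this limit is the integral of $a$ against a bounded multiple of $\sigma$.

After an integration by parts, the second term gives
$$\frac ih\int\overline{\chi\,hD_iw}\;[g^{ij},\phi(hD)]\,hD_ju\,dz+o(1).\tag{4.3}$$
Since $h^{-1}[g^{ij},\phi(hD)]$ is bounded, we may insert $\theta(hD)$ on both sides of the commutator.

Choose a cutoff function $\vartheta$ equal to $1$ near the origin, with support so small that $\vartheta(2\xi)=0$ on $\mathrm{supp}\,\sigma$. Define the smooth symbols
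$$\Psi_k=\vartheta(\xi-\xi')\int_0^1\partial_{\xi_k}\phi\big(\tau,\xi'+s(\xi-\xi')\big)\,ds+\big(1-\vartheta(\xi-\xi')\big)\frac{\xi_k-\xi_k'}{|\xi-\xi'|^2}\big(\phi(\tau,\xi)-\phi(\tau,\xi')\big).$$
They satisfy $(\xi_k-\xi'_k)\Psi_k=\phi(\tau,\xi)-\phi(\tau,\xi')$. On the Fourier side, the operator $\frac ih[g^{ij},\phi(hD)]$ therefore preserves $\tau$ and has the kernel
$$-(2\pi)^{-d}\,\widehat{\partial_kg^{ij}}(\xi-\xi')\,\Psi_k(h\tau,h\xi,h\xi').$$
Expand $\theta(\zeta)\Psi_k\theta(\zeta')$ in a rapidly convergent series of products $\phi_l(\zeta)\phi_l'(\zeta')$. The operator becomes a series of terms $-\phi_l(hD)\,\partial_kg^{ij}\,\phi_l'(hD)$, in which $\chi$ can be commuted with $\phi_l(hD)$ at a total cost $O(h)$. Thus (4.3) converges to
$$-Q^{\partial_kg^{ij}}\big(\chi(z)\phi(\zeta)\,\xi_i\xi_j'\,\Psi_k\,\theta(\zeta')\big).$$
For $\zeta'=\zeta$ we have $\Psi_k=\partial_{\xi_k}\phi$. For $\zeta'=\iota\zeta$ we have $\phi\Psi_k=\phi^2\xi_k/(2|\xi|^2)$ on $\mathrm{supp}\,\sigma$. By (3.6), the last limit equals
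$$-\frac12\int G_k^{ij}\xi_i\xi_j\,\partial_{\xi_k}a\,d\mu+\int a\,\frac{\xi_i\xi_j\xi_k}{2|\xi|^2}\,(\partial_kg^{ij})^-d\sigma .$$
Substitution in (4.2) gives (4.1). **Q.E.D.**

The right hand side of (4.1) allows an exchange of energy between $\xi$ and $-\xi$. For this reason we follow the symmetrised measure $\sigma$, and let time run in either direction along a ray. For $\mathsf w=(t,x,\nu)$, let $\mathcal Z(\mathsf w)$ be the set of vectors
$$(\dot t,\dot x,\dot\nu)=\big(\beta,\ g^{ij}\nu_j,\ -\tfrac12G_k^{ij}\nu_i\nu_j\big),\qquad|\beta|\le1,\quad G\in\mathcal F(x).$$
This field has compact convex values and closed graph. For a real function $A(\mathsf w)$, put
$$\mathcal H[A]=\max_{Z\in\mathcal Z}Z\cdot\nabla A .$$

Apply (4.1) to $a=A(z,\xi/\tau)/(2\tau)$, suitably cut off in $\tau$, and then do the same with $-A\circ\iota$ in place of $A$. Adding the two identities, we obtain
$$\int\big(\mathcal H[A]+C_0|A|\big)\,d\sigma\ge0,\qquad A\in C_c^1(O\times\mathbf R^d),\tag{4.4}$$
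where $C_0$ does not depend on the sequence. This inequality is linear in the measure, so it survives the superposition of many scales.

### Arbitrary sequences

**Lemma 3.** *Under (H), inequality (4.4) holds for the H-measure of any weakly null sequence in $\mathcal W^+$.*

Dem. Let $\Phi$ be the sum of $\mathcal H[A]+C_0|A|$ and its composition with $\iota$. Then (4.4) says that $\int\Phi\,d\mu\ge0$. As $\Phi$ is upper semicontinuous and compactly supported, it suffices to prove $\int f\,d\mu\ge0$ for every finite sum $f=\sum_l\chi_l(z)\phi_l(\nu)\ge\Phi$ with real, smooth, compactly supported factors. Put
$$\mathsf q(v)=\mathrm{Re}\sum_l\int\chi_l\,\bar v\;\phi_l(D_x/D_t)(\chi_*v)\,dz,$$
where the multipliers are set to zero for $\tau\le0$.

Along a weakly null sequence in $\mathcal W^+$, the form $\mathsf q$ converges to the integral of $f$ against the H-measure. Along a normalised sequence in $\mathcal W_h$, its limit is non-negative by (4.4). Arguing by contradiction, we find $\varepsilon(h)\to0$ such that
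$$\mathsf q(v)\ge-\varepsilon(h)\|v\|^2,\qquad v\in\mathcal W_h .$$

Take a real $\beta\in C_c^\infty((1/2,2))$ with $\sum_k\beta(2^{-k}\lambda)^2=1$ for $\lambda>0$, and put $\beta_k=\beta(2^{-k}D_t)$. For a cutoff function $\chi$ and $k\ge0$, the kernel of the commutator gives
$$\|[\chi,\beta_k]v\|_{L^2}\le C2^{-k}\|v\| .$$
Since $\beta_k$ commutes with Fourier multipliers, any $v\in\mathcal W^+$ containing only frequencies $\lambda\ge2^{k_0}$ satisfies
$$\mathsf q(v)=\sum_{k\ge k_0}\mathsf q(\beta_kv)+O(2^{-k_0})\|v\|^2\ge-\Big(\sup_{k\ge k_0}\varepsilon(2^{-k})+C2^{-k_0}\Big)\|v\|^2 .$$
For fixed $k_0$, the part of a weakly null sequence with $\lambda<2^{k_0}$ converges strongly to zero. We conclude by letting $k_0\to\infty$. **Q.E.D.**

**Theorem 3. (propagation principle)** *Assume (H). Let $\mu$ be the one-scale H-measure, with an arbitrary characteristic length, of a weakly null sequence in $\mathcal W^+$. For every $(t_0,x_0,\nu_0,\tau_0)\in\mathrm{supp}\,\sigma$ there are a generalised bicharacteristic $(x(s),\nu(s))$ and a $1$-Lipschitz function $t(s)$, equal to $(x_0,\nu_0)$ and $t_0$ at $s=0$, such that*
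$$(t(s),x(s),\nu(s),\tau_0)\in\mathrm{supp}\,\sigma,\qquad s\in\mathbf R .$$
*The same holds for the H-measure, with the variable $\tau$ omitted.*

Dem. **I.** Consider first the H-measure, and let $S=\mathrm{supp}\,\sigma$ in a chart. Let $\mathsf w\notin S$ be close to $S$, and let $\mathsf w_0$ be a nearest point of $S$. We claim that there are $Z_\pm\in\mathcal Z(\mathsf w_0)$ with
$$\pm Z_\pm\cdot(\mathsf w-\mathsf w_0)\le0 .\tag{4.5}$$

The function
$$f(\mathsf w')=|\mathsf w-\mathsf w_0|^2-|\mathsf w-\mathsf w'|^2-|\mathsf w'-\mathsf w_0|^2$$
vanishes at $\mathsf w_0$, has gradient $2(\mathsf w-\mathsf w_0)$ there, and is at most $-|\mathsf w'-\mathsf w_0|^2$ on $S$. If $Z_+$ did not exist, then by the closed graph property $Z\cdot\nabla f\ge c_0>0$ for all $Z\in\mathcal Z(\mathsf w')$ and all $\mathsf w'$ near $\mathsf w_0$. Apply Lemma 3 to $A=-(f+\varepsilon)_+^2$, cut off outside a neighbourhood of $\mathsf w_0$. For small $\varepsilon$ this gives
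$$(-2c_0+C_0\varepsilon)\int(f+\varepsilon)_+\,d\sigma\ge0,$$
which is impossible because $\mathsf w_0\in S$. Taking $A=(f+\varepsilon)_+^2$ gives $Z_-$ in the same way.

**II.** We construct the curve by proximal aiming [11]. Starting at the given point of $S$, put $\mathsf w_{j+1}=\mathsf w_j+\varepsilon Z_j$, where $Z_j$ is the vector $Z_+$ associated to $\mathsf w_j$. If $\mathsf w_j\in S$, any $Z_j\in\mathcal Z(\mathsf w_j)$ will do. By (4.5),
$$\mathrm{dist}(\mathsf w_{j+1},S)^2\le\mathrm{dist}(\mathsf w_j,S)^2+C\varepsilon^2 .$$
On a fixed short interval the polygons thus stay within $C\sqrt\varepsilon$ of $S$. By the closure theorem, a subsequence converges to a solution of $\dot{\mathsf w}\in\mathcal Z(\mathsf w)$ lying in $S$. The vectors $Z_-$ give a solution for negative $s$.

As $S^*M$ is compact, the length of the interval can be chosen uniformly, and we concatenate the pieces. On $S$ we have $|\nu|_g=1$, so $(x,\nu)$ is a generalised bicharacteristic.

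**III.** For the one-scale H-measure, choose functions $\varrho_j$ as in (2.3), with $\varrho_j(\tau_0)=1$ and supports shrinking to $\tau_0$. By (2.3) and part II, there is a curve $\mathsf w_j(s)$ through $(t_0,x_0,\nu_0)$ in the support of the projection of $\varrho_j^2\sigma$. For each $s$ there is then a $\tau_j(s)\in\mathrm{supp}\,\varrho_j$ with $(\mathsf w_j(s),\tau_j(s))\in\mathrm{supp}\,\sigma$. A locally uniform limit of these curves has the required properties. **Q.E.D.**

## 5. Some applications

### Geometric control on Lipschitz surfaces

**Theorem 4. (observability)** *Let $M$ be a closed surface with any Lipschitz metric and density or, more generally, assume (H). If $\omega$ satisfies the geometric control condition in time $T$, then all finite energy solutions satisfy*
$$E(U)\le C\int_0^T\!\!\int_\omega|\partial_tU|^2\,\kappa\,dx\,dt .\tag{5.1}$$

Dem. We must bound $\|u\|$ by $C\|u\|_{L^2((0,T)\times\omega)}$ for $u\in\mathcal W$. Choose an open interval $I\Subset(0,T)$ of length $T'$, such that the geometric control condition still holds in time $T'$.

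**I.** We claim that, for some $\Lambda$,
$$\|u\|^2\le C\|u\|_{L^2(I\times\omega)}^2+C\sum_{|\lambda|\le\Lambda}\|u_\lambda\|_{L^2}^2 .\tag{5.2}$$
Otherwise there is a normalised, weakly null sequence $u_n$ tending to zero in $L^2(I\times\omega)$. Split it into its parts $u_n^\pm$ with $\pm\lambda>0$, discarding the strongly null part with $\lambda=0$.

Let $\chi\in C_c^\infty(I)$. By orthogonality of the eigenspaces, the Fourier transforms in time of $\chi u_n^+$ and $\chi u_n^-$ concentrate on opposite half-lines. These functions are therefore asymptotically orthogonal in $L^2(\mathbf R\times\omega)$, and both tend to zero there.

One of the sequences $u_n^+$ and $\overline{u_n^-}$ has a subsequence whose norms converge to a positive number. Its H-measure vanishes over $I\times\omega$ and charges every time interval. Hence its support contains a point whose time coordinate $t_0$ is the midpoint of $I$.

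Theorem 3 provides a curve through this point. For $|s|<T'/2$ we have $t(s)\in I$, and so $x(s)\notin\omega$. As $\omega$ is open, the same holds for $|s|=T'/2$. This contradicts the geometric control condition.

**II.** The low frequencies are removed by the compactness and uniqueness argument of [4]. By (5.2), the space $\mathcal N_I$ of waves vanishing on $I\times\omega$ is finite-dimensional, and the low frequency seminorm is a norm on it.

Let $\mathcal N\subseteq\mathcal N_I$ consist of the waves vanishing on $(0,T)\times\omega$. For $u\in\mathcal N$, the difference quotients in time belong to $\mathcal N_I$ and converge in that seminorm. Hence $\partial_tu\in\mathcal N$. If $\mathcal N\ne\{0\}$, it contains an eigenvector of $\partial_t$, which yields an eigenfunction of $\Delta$ vanishing on $\omega$.

This is excluded by unique continuation from open sets, valid for elliptic equations with Lipschitz principal coefficients and bounded lower order terms [21, Section 17.2]. Thus $\mathcal N=\{0\}$, and compactness removes the last term of (5.2) once $I$ is replaced by $(0,T)$. **Q.E.D.**

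By duality, (5.1) gives exact controllability from $\omega$ in time $T$. It also gives uniform exponential decay of energy for any bounded non-negative damping which is bounded below by a positive constant on $\omega$ [20].

**Corollary 1.** *Let $\Omega\subset\mathbf R^2$ be a smooth bounded domain, and let $\rho,k$ be positive Lipschitz functions on $\overline\Omega$. Equip the double of $\Omega$ with the even extension of the metric $(\rho/k)\,dx^2$. Suppose that every generalised geodesic of length $T$ on the double has a projection meeting the open set $\omega\subseteq\Omega$. Then the equation $\rho\,\partial_t^2U=\mathrm{div}(k\nabla U)$, with Dirichlet or Neumann conditions, is observable from $\omega$ in time $T$.*

Dem. Euclidean normal coordinates make the double a smooth closed surface, on which the even extensions of the metric and of the density $\rho\,dx$ are Lipschitz. Extend $U$ by odd or even reflection, respectively, and apply Theorem 4. **Q.E.D.**

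These rays may creep along concave parts of the boundary, so the hypothesis is in general stronger than the one in [4].

### Failure in higher dimensions

We shall construct two crossing beams which pass their energy back and forth. Each ray eventually enters $\omega$, but it carries no energy when it does.

For a large integer $N$, let
$$\Gamma=\{(m_1,m_2)\in\mathbf Z^2:\ m_1+m_2\equiv0\bmod2N\},\qquad\mathbf T=\mathbf R^2/\Gamma .$$
The horizontal strips $\{x_2\in[0,\frac18]+\mathbf Z\}$ and the vertical strips $\{x_1\in[0,\frac18]+\mathbf Z\}$ cross in the squares $(m_1,m_2)+[0,\frac18]^2$. We give such a square the index $j=m_1+m_2$ modulo $2N$. The piece of a strip between squares of indices $j$ and $j+1$ is called an *edge of index $j$*.

**Lemma 4.** *There are bounded real functions $a_1,a_2,V$ on $\mathbf T$, with $a_1,a_2\not\equiv0$ and $|V|\le C/N$, such that in the sense of distributions*
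$$\partial_1a_1=-Va_2,\qquad\partial_2a_2=Va_1 .\tag{5.3}$$
*The function $a_1$ is supported in the horizontal strips and vanishes on their edges of index $N$. The function $a_2$ is supported in the vertical strips and vanishes on their edges of index $0$. The constant $C$ is absolute.*

Dem. Put
$$\beta_j=\sin^2\frac{\pi j}{2N},\qquad\alpha_j=1-\beta_j,\qquad\delta_j=\beta_j-\beta_{j-1},\qquad f(s)=6s(1-s).$$
On each square use rescaled coordinates $(s_1,s_2)\in[0,1]^2$. On the edges of index $j$, let $a_1^2=A_j(s_2)$ and $a_2^2=B_j(s_1)$. Here $A_j=\alpha_j$ and $B_j=\beta_j$, except that
$$A_0=\alpha_1+\beta_1f(s_2),\qquad B_N=\alpha_1+\beta_1f(s_1).$$
In particular, $A_N=B_0=0$.

On a square of index $j$, define $a_1,a_2\ge0$ by
$$a_1^2=A_{j-1}(s_2)-\int_0^{s_1}R_j(s,s_2)\,ds,\qquad a_2^2=B_{j-1}(s_1)+\int_0^{s_2}R_j(s_1,s)\,ds,$$
where
$$R_j=\begin{cases}\delta_jf(s_2),&j=0,1,\\ \delta_jf(s_1),&j=N,N+1,\\ \delta_j,&\text{otherwise.}\end{cases}$$
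Since $\int_0^1f=1$ and $\delta_1=\delta_N=-\delta_0=-\delta_{N+1}=\beta_1$, the outgoing values are exactly $A_j$ and $B_j$. Thus (5.3) holds with $V=4R_j/(a_1a_2)$ inside the squares, and $V=0$ elsewhere.

It remains to bound $V$. For $j=1$ we have $a_1^2\ge\alpha_1\ge1/2$ and
$$a_2^2=\beta_1s_2^2(3-2s_2)\ge\beta_1s_2^2,\qquad|R_1|\le6\beta_1s_2 .$$
Hence $|V|\le C\sqrt{\beta_1}\le C/N$. The indices $0$, $N$ and $N+1$ are treated in the same way, after reflecting or interchanging the variables.

For any other $j$, put $\vartheta=(2j-1)\pi/(4N)$. Then $|\delta_j|=2\sin\frac\pi{2N}\,|\sin\vartheta\cos\vartheta|$, while
$$a_1^2\ge\min(\alpha_{j-1},\alpha_j)\ge C^{-1}\cos^2\vartheta,\qquad a_2^2\ge\min(\beta_{j-1},\beta_j)\ge C^{-1}\sin^2\vartheta .$$
Again $|V|\le C/N$. **Q.E.D.**

**Theorem 5. (counterexample)** *On every smooth closed manifold $M$ of dimension $d\ge3$ there are a Lipschitz metric $g$ and an open set $\omega$ with the following properties.*

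*a) The metric is differentiable at every point, and smooth outside an embedded two-dimensional torus.*

*b) The set $\omega$ satisfies the geometric control condition in some finite time.*

*c) There are $\lambda_k\to\infty$ and $L^2$-normalised smooth functions $u_k$, vanishing on $\omega$, with*
$$\|(\Delta_g+\lambda_k^2)u_k\|_{L^2}=o(\lambda_k).$$

*Consequently, for the Riemannian density, (5.1) fails for every $T>0$.*

Dem. **I. The metric.** Let $B_r$ denote the ball of radius $r$ about the origin in $\mathbf R^{d-2}$. Embed $\mathbf T\times B_2$ in a coordinate ball of $M$. Choose a smooth metric $g_0$ on $M$ which equals $dx^2+dy^2$ on $\mathbf T\times B_1$.

Take disjoint balls in $B_{1/16}\setminus\{0\}$, shrinking to the origin. In the $k$-th ball choose an $L^2$-normalised $\varphi_k\in C_c^\infty$, and a cutoff function $0\le\vartheta_k\le1$ equal to $1$ near $\mathrm{supp}\,\varphi_k$.

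Let $a_{1,k},a_{2,k},V_k$ be mollifications of the functions in Lemma 4, with radii less than $1/16$ and tending to zero. Then $|V_k|\le C/N$, and the errors
$$e_{1,k}=\partial_1a_{1,k}+V_ka_{2,k},\qquad e_{2,k}=\partial_2a_{2,k}-V_ka_{1,k}$$
tend to zero in $L^2(\mathbf T)$. For $h_k^{-1}\in2\pi\mathbf N$, define
$$g=\eta\,g_0,\qquad\eta=1-\frac8d\sum_kh_kV_k(x)\,\vartheta_k(y)\sin\frac{x_1-x_2}{h_k}.$$

The terms have disjoint supports. If each $h_k$ is small enough, then $\frac12\le\eta\le2$, the Lipschitz constant of $\eta$ is at most $C/N$, and $|\eta-1|\le|y|^2$. This proves (a).

**II. The rays.** Let $K\subset\mathbf R^2$ be the closed $\frac1{16}$-neighbourhood of $\mathrm{supp}\,a_1\cup\mathrm{supp}\,a_2$, and put
$$\omega=M\setminus\big((K/\Gamma)\times\overline B_{1/16}\big).$$
A generalised geodesic of length $T$ avoiding $\omega$ lifts to a curve $\gamma$ in $K\times\overline B_{1/16}$. By (2.2), its Euclidean speed lies in $[\frac12,2]$, and $|\ddot\gamma|\le C/N$.

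Let $I=[-\frac18,\frac14]$, and consider the closed set
$$\mathcal G=\big(\{x_1\in I+\mathbf Z\}\cup\{x_2\in I+\mathbf Z\}\big)\times\overline B_1 .$$
A complete straight line in $\mathcal G$ has constant $y$, and is parallel to the $x_1$-axis or the $x_2$-axis. Indeed, otherwise it would spend only a fraction $3/8$ of the time in each of the two families of strips. By compactness there is an $\ell$, independent of $N$, such that every segment in $\mathcal G$ of length at least $\ell$ makes an angle at most $1/100$ with one of these axes.

Fix $N$ so large that $\gamma$ stays within $1/16$ of each of its tangent lines for a time $2\ell$. The corresponding tangent segments lie in $\mathcal G$. On $[0,T-2\ell]$, the velocity $\dot\gamma$ thus makes an angle at most $1/100$ with one of the four axial directions. By continuity it is always the same direction; suppose that it is parallel to the $x_1$-axis.

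Whenever $x_1\in\frac12+\mathbf Z$, the curve lies within $1/16$ of a horizontal strip. Between two consecutive such moments $x_2$ changes by less than $1/50$, so the strip is always the same. Among any $2N$ consecutive such moments, one finds the curve over an edge of index $N$. There its distance from the supports of $a_1$ and $a_2$ exceeds $1/16$, which is impossible.

The vertical case is identical, using the edges of index $0$. Hence $T\le2\ell+CN$, and (b) follows.

**III. The quasimodes.** Write $h=h_k$. On $\mathbf T\times B_1$ we have $\Delta_g+h^{-2}=\eta^{-1}h^{-2}L$, where
$$L=h^2\Delta_{x,y}+\Big(\frac d2-1\Big)h^2\,\nabla\log\eta\cdot\nabla+\eta .$$
On the support of $\varphi_k$,
$$\eta-1=-\frac8d\,hV_k\sin\frac{x_1-x_2}h,\qquad\nabla\log\eta=-\frac8d\,V_k\cos\frac{x_1-x_2}h\;(1,-1,0)+O_k(h).$$
Put $v_k=\varphi_k\,(a_{1,k}e^{ix_1/h}+a_{2,k}e^{ix_2/h})$. Expanding the sine and the cosine, we obtain
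$$Lv_k=2ih\,\varphi_k\big(e_{1,k}e^{ix_1/h}+e_{2,k}e^{ix_2/h}\big)+h\,r_k+O_k(h^2),$$
where
$$r_k=\varphi_kV_k\big(c_1a_{1,k}\,e^{i(2x_1-x_2)/h}+c_2a_{2,k}\,e^{i(2x_2-x_1)/h}\big)$$
and the constants $c_1,c_2$ depend only on $d$.

Both wave vectors in $r_k$ have squared length $5$, so $Lr_k=-4r_k+O_k(h)$. Therefore $u_k=v_k+\frac h4r_k$ satisfies
$$\|Lu_k\|_{L^2}\le Ch\big(\|e_{1,k}\|_{L^2}+\|e_{2,k}\|_{L^2}\big)+O_k(h^2).$$
The function $u_k$ vanishes on $\omega$. Choosing each $h_k$ small enough, we ensure that $\|Lu_k\|_{L^2}=o(h_k)$, and that $\|u_k\|^2_{L^2}$ tends to $\|a_1\|_{L^2}^2+\|a_2\|_{L^2}^2>0$. After normalisation this is (c), with $\lambda_k=1/h_k$.

Finally, $\lambda_k^{-1}e^{i\lambda_kt}u_k$ solves the wave equation with a source which is $o(1)$ in $L^2$, uniformly in $t$. Let $U_k$ be the exact solution with the same initial data. Then $E(U_k)\ge1$, while the energy inequality gives $\partial_tU_k\to0$ in $L^2((0,T)\times\omega)$ for every $T$. **Q.E.D.**

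### Concluding remarks

Theorems 4 and 5 show that the geometric control theorem on closed manifolds extends to all Lipschitz metrics in dimension two, and in no higher dimension. Part II of the last proof uses only a bound on the acceleration. The counterexample therefore applies to any notion of ray satisfying that bound.

Although the perturbation in Theorem 5 has Lipschitz constant $O(1/N)$, there is no conflict with the stability theorem of [7], because $g_0$ and $\omega$ depend on $N$.

We do not claim that the geometric control condition is necessary in Theorem 4, since some generalised geodesics may carry no waves. Nor do we determine whether a weaker observability inequality, with a loss of derivatives, survives in Theorem 5. In dimensions $d\ge3$, a condition covering all Lipschitz metrics will have to take account of the part of the distributions $Q^V$ which couples transversal directions.
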